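# Tight subsampling of dense constraint satisfaction problems by leaving one node out

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a dense constraint satisfaction problem of arity $r$ over an alphabet of size $q$. We determine how many random variables must be kept to preserve its optimum. Up to a factor $\log^5(r/\varepsilon)$, the answer is $r^{5/2}\log^2 q/\varepsilon^2$ for additive error $\varepsilon$, and $r^2\log^2 q/\varepsilon$ for one-sided testing of satisfiability. We also obtain the tight bound for relative error. Consequently, $q$-colourability is testable with $\tilde O(1/\varepsilon)$ vertices uniformly in $q$, and the 2010 conjecture of Bogdanov and Li on bipartiteness holds. The proof adapts the vertex-exposure argument behind the network jackknife.

## 1. The problem and the results

An *instance* of arity $r\ge2$ has variables $[n]$, an alphabet $[q]$ with $q\ge 2$, and a cost $c_e:[q]^e\to[0,1]$ for each $r$-set $e\subseteq[n]$. For $S\subseteq[n]$ and an assignment $f$, let $\operatorname{cost}_S(f)$ be the average of $c_e(f)$ over the $r$-sets $e\subseteq S$. Put
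$$\operatorname{opt}(S)=\min_f\operatorname{cost}_S(f),\qquad \operatorname{opt}=\operatorname{opt}([n]).$$
An instance with $0/1$ costs is *satisfiable* if $\operatorname{opt}=0$ and *$\varepsilon$-far* if $\operatorname{opt}\ge\varepsilon$. A *one-sided tester* always accepts satisfiable instances and rejects $\varepsilon$-far ones with probability at least $2/3$.

Throughout, $S$ is a uniformly random $k$-subset of $[n]$ and $L=\ln q$. The letter $C$ denotes absolute constants, which may change from line to line.

### Previous results

**Preserving the optimum.** This question goes back to Goldreich, Goldwasser and Ron [GGR]. For Boolean alphabets and fixed arity, $k=\tilde O(\varepsilon^{-4})$ gives additive error $\varepsilon$ [AFKK, RV, MS]. Barak, Hardt, Holenstein and Steurer [BHHS] treated large alphabets at fixed arity. The best current bounds are:

- $\Theta(\varepsilon^{-2})$ for fixed $r$ and $q$, by Bei and Wu [BW]. Their constant contains a factor $q^r$. See also [BK, He] for Max-Cut.
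- $\tilde O(r^{12}\log^2q/\varepsilon^6)$ in general, by Bernasconi, Castiglioni, Celli, Farina and Malavolta [BCCFM].

**Testing satisfiability.** The best bounds are $\tilde O(qr^3/\varepsilon)$, by Blais and Seth [BS], and $\tilde O(r^{12}\log^2q/\varepsilon^7)$ [BCCFM]. For graph $q$-colourability the best upper bound is Xu's $O(q\log q/\varepsilon)$, and the known lower bound is $\Omega(\log q/\varepsilon)$; see [Xu].

Gishboliner and Shapira [GS, §2.1] pose the problem of finding the true dependence on $r$, $q$ and $\varepsilon$. The question whether $\operatorname{polylog}(q)\cdot\tilde O(r/\varepsilon)$ variables suffice is recorded in [BCCFM, §1.2].

**Relative error.** Bogdanov and Li [BL] conjectured that if a graph is $\varepsilon$-far from bipartite, then a random induced subgraph on $\tilde O(1/\varepsilon)$ vertices is $\tilde\Omega(\varepsilon)$-far with probability $1/2$. They proved this for almost regular graphs, following work of Gonen and Ron on graphs of maximum degree $O(\varepsilon n)$.

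### New results

There are absolute constants $C,c_0>0$ for which the following hold.

**Theorem 1 (the optimum).** *Let $0<\varepsilon\le\gamma\le1/2$.*

*(a) If $n\ge k\ge C\,\dfrac{r^{5/2}L^2}{\gamma\varepsilon}\ln^5(r/\varepsilon)$, then every instance satisfies*
$$\mathbb E\,|\operatorname{opt}(S)-\operatorname{opt}|\le\gamma\operatorname{opt}+\varepsilon .$$

*(b) If $\gamma\le c_0$ and $r\le k\le c_0\dfrac{r^{5/2}L^2}{\gamma\varepsilon}$, there are $0/1$ instances with arbitrarily large $n$ for which $\operatorname{opt}-\mathbb E\operatorname{opt}(S)>\gamma\operatorname{opt}+\varepsilon$.*

The additive problem is the case $\gamma=\varepsilon$.

**Theorem 2 (satisfiability).** *Let $0<\varepsilon\le1/2$.*

*(a) If an instance is $\varepsilon$-far and $n\ge k\ge C\,\dfrac{r^2L^2}{\varepsilon}\ln^5(r/\varepsilon)$, then $\operatorname{opt}(S)>0$ with probability at least $2/3$.*

*(b) If $\varepsilon\le c_0$, then for infinitely many $n$ every one-sided tester must examine at least $c_0r^2L^2/\varepsilon$ variables.*

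Thus a one-sided tester can be polylogarithmic in $q$ and nearly linear in $1/\varepsilon$ at the same time, but it cannot be linear in $r$.

Theorem 1(b) also shows that the sample size $\operatorname{poly}(1/\varepsilon)\cdot\log q$ quoted in [AIM] must be corrected to $\operatorname{poly}(1/\varepsilon)\cdot\log^2q$, even for $r=2$. This does not affect their conclusion that $\mathsf{AM}(2)=\mathsf{AM}$.

**Corollary 3.**

1. *The $q$-colourability of graphs and of $r$-uniform hypergraphs has a one-sided tester that samples $O(\varepsilon^{-1}\log^7(1/\varepsilon))$ vertices. The constant is independent of $q$ and $r$.*
2. *If a graph is $\varepsilon$-far from bipartite, then a random induced subgraph on $O(\varepsilon^{-1}\log^5(1/\varepsilon))$ vertices is $\varepsilon/2$-far with probability at least $0.9$. Thus the Bogdanov–Li conjecture holds.*

*Proof.* (1) A random colouring shows that $\varepsilon$-far instances exist only if $\varepsilon\le q^{1-r}$. In that case $rL\le2\ln(1/\varepsilon)$. Apply Theorem 2(a).

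(2) Apply Theorem 1(a) with parameters $1/40$ and $\varepsilon/40$. The expected error is at most $\operatorname{opt}/20$, and Markov's inequality finishes the proof. ∎

Bogdanov and Li [BL, Theorem 2] proved that their conjecture yields a one-sided bipartiteness tester running in time $O(\varepsilon^{-c})$ for some $c<2$. That result is now unconditional. Nonadaptive testers need $\Omega(\varepsilon^{-2})$ queries [BT], so adaptivity gives a polynomial saving for bipartiteness.

**Scope.** The logarithmic gap remains. For fixed $r$ and $q$, the additive bound of [BW] and the colourability bound of [Xu] have no logarithms in $1/\varepsilon$ and are not superseded. Theorem 1(b) concerns the estimator $\operatorname{opt}(S)$, not arbitrary estimators.

### Method

Lin, Lunde and Sarkar [LLS] bound the variance of a network statistic in two moves. They expose the nodes one at a time, and they use exchangeability to control each exposure by leave-one-node-out differences. We use the same two moves to bound the *bias* of an optimized statistic. The chain rule for entropy replaces the orthogonality of martingale increments, and the $\ell^1$ jackknife sum replaces the sum of squares. The size of this sum explains both exponents of $r$.

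Several other ingredients are borrowed. Sequential best responses appear in [GGR, MS, BHHS]. Bounding bias by mutual information is due to Russo and Zou [RZ], and chaining such bounds is due to Asadi, Abbe and Verdú [AAV]. We use empirical Bernstein bounds in the spirit of [MP]. The lower-bound gadget is modelled on square-root Merlin–Arthur communication protocols [AW].

## 2. Jackknife stability

Call an instance of arity $R$ **$(\kappa,\delta)$-stable** if there are functions $c^-_{E'}:[q]^{E'}\to[0,1]$, one for each $(R-1)$-set $E'$, such that
$$\sum_{v\in E}\bigl|c_E(f)-c^-_{E\setminus v}(f)\bigr|\le\kappa\,\bigl(c_E(f)+\delta\bigr)\tag{1}$$
for every $R$-set $E$ and every assignment $f$.

**Theorem 4.** *There is an absolute constant $C_*$ with the following property. Let $R\ge2$, $\kappa\ge1$ and $0<\varepsilon\le\gamma\le1/2$. If an instance of arity $R$ is $(\kappa,\varepsilon)$-stable and*
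$$n\ge k\ge C_*\frac{\kappa R^2L^2\ln^4(R/\varepsilon)}{\gamma\varepsilon},$$
*then $\mathbb E|\operatorname{opt}(S)-\operatorname{opt}|\le\gamma\operatorname{opt}+\varepsilon$.*

We prove this in Sections 3 and 4. Doubling the arity makes any instance stable.

**Lemma 5.** *Fix an instance of arity $r$ with $n\ge2r$. Let $0<\delta\le1/2$ and $\ell=\ln(1/\delta)$.*

*(a) There is a $(\sqrt{8r\ell},\delta)$-stable instance of arity $2r$ with the same $\operatorname{cost}_S$ for every $|S|\ge2r$.*

*(b) If the costs are $0/1$, there is a $(2\ell,\delta)$-stable instance of arity $2r$ whose optimum is at least $\operatorname{opt}/2$, and whose optimum on $S$ is zero whenever $\operatorname{opt}(S)=0$.*

*Proof.* Fix a $2r$-set $E$ and an assignment, which we omit from the notation.

(a) This is the usual proof of the level-one inequality for Boolean functions. Let $c_E$ and $c^-_{E\setminus v}$ be the averages of $c_e$ over the $r$-subsets of $E$ and of $E\setminus v$, respectively. Let $e$ be a uniform $r$-subset of $E$. Put $s_v=1$ if $v\in e$ and $s_v=-1$ otherwise. Then
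$$c_E-c^-_{E\setminus v}=\mathbb E[c_es_v].$$
So the left side of (1) equals $\mathbb E[c_e\Xi]$, where $\Xi=\sum_v\sigma_vs_v$ for suitable fixed signs $\sigma_v$.

The variable $\Xi$ is a centred sum of $r$ draws without replacement from a population in $[-2,2]$. By Hoeffding [Ho63], $\mathbb E\exp(\lambda\Xi)\le\exp(2\lambda^2r)$. Take $\lambda=\sqrt{\ell/(2r)}$. Since $x\le\exp(x)$ and $0\le c_e\le1$,
$$\lambda\,\mathbb E[c_e\Xi]\le2\ell\,c_E+\mathbb E\exp(\lambda\Xi-2\ell)\le2\ell c_E+\delta\le2\ell(c_E+\delta).$$
Dividing by $\lambda$ proves (a).

(b) Call a set *bad* if it contains a violated constraint. Let $p_m$ be the fraction of $m$-subsets of $E$ that are bad, so $0=p_{r-1}\le p_r\le\dots\le p_{2r}$. Put
$$\rho=\delta^{1/r},\qquad w_m=(1-\rho)\rho^{m-r},\qquad c_E=\sum_{m=r}^{2r}w_mp_m.$$
The weights sum to $1-\rho^{r+1}\in[1/2,1]$. Hence $p_r/2\le c_E\le 1$, and $c_E=0$ if $E$ is not bad. This gives both claims about the optimum.

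Let $T_m$ be a uniform $m$-subset of $E$, and put $c^-_{E\setminus v}=\sum_mw_m\Pr(T_m\setminus v\text{ is bad})$. This depends only on $E\setminus v$ and its labels, and it is at most $c_E$. The left side of (1) is therefore $\sum_mw_m\,m\,(p_m-p_{m-1})$. Summation by parts bounds this by
$$2r\Bigl[\sum_{m=r}^{2r-1}(w_m-w_{m+1})p_m+w_{2r}\Bigr]\le2r(1-\rho)(c_E+\delta)\le2\ell(c_E+\delta).\qquad∎$$

**Proof of Theorems 1(a) and 2(a).** Theorem 1(a) follows from Theorem 4 and Lemma 5(a) with $\delta=\varepsilon$.

For Theorem 2(a), use Lemma 5(b) with $\delta=\varepsilon/12$. The new instance has optimum $\operatorname{opt}'\ge\varepsilon/2$. Theorem 4 with parameters $1/6$ and $\varepsilon/12$ gives $\mathbb E|\operatorname{opt}'(S)-\operatorname{opt}'|\le\operatorname{opt}'/3$. Hence $\Pr(\operatorname{opt}(S)=0)\le\Pr(\operatorname{opt}'(S)=0)\le1/3$. ∎

## 3. The cost of replacing one node

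The next lemma compares a sampled node $X$, on which all labels may depend, with a fresh node $Y$. All random variables in its statement take finitely many values. Entropy and mutual information use natural logarithms.

Let $\mathbf Z$ be a random state, and let $(X,A)\in[n]\times[q]$ be a function of $\mathbf Z$. Let $\omega_1,\omega_2,\dots$ be observations that are i.i.d. given $\mathbf Z$. Let $Y$ have the law of $X$ and be independent of everything else. For a fixed function $D(y,a,\omega)\in[-1,1]$, put
$$d(y,a)=\mathbb E[D(y,a,\omega_1)\mid\mathbf Z],\qquad\psi(y)=\min_ad(y,a),$$
$$u=d(X,A),\qquad\alpha=\mathbb E|D(X,A,\omega_1)|.$$
Fix an integer $J\ge1$ and let $\Lambda=\lceil L\rceil+J$. For $0\le j\le J$ put
$$n_j=\Lambda2^j,\qquad B_j=2^{-j},\qquad\iota_j=\mathrm I(X;\omega_1,\dots,\omega_{n_j}),\qquad K=\sum_{j=0}^JB_j\iota_j.$$

**Lemma 6.** $\ \mathbb E\psi(Y)-\mathbb Eu\le C\bigl(\sqrt{\alpha JK}+K+2^{-J/2}\bigr)$.

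*Proof.* **Step 1: change of measure.** Let $P_j$ be the law of $(X,\omega_1,\dots,\omega_{n_j})$, and let $Q_j$ be the law of $(Y,\omega_1,\dots,\omega_{n_j})$. Relative entropy dominates squared Hellinger distance, so
$$\sum\bigl(\sqrt{P_j}-\sqrt{Q_j}\bigr)^2\le\iota_j.$$
Let $w_j=(1-Q_j/P_j)_+$, evaluated at $(X,\omega_1,\dots,\omega_{n_j})$. Since $1-x\le2(1-\sqrt x)$, we have $\mathbb Ew_j^2\le4\iota_j$. For every set $\mathcal E$ of outcomes,
$$Q_j(\mathcal E)\ge\mathbb E_{P_j}[(1-w_j)\mathbf 1_{\mathcal E}],\tag{2}$$
$$Q_j(\mathcal E)-P_j(\mathcal E)\le2\sqrt{\iota_jP_j(\mathcal E)}+\iota_j.\tag{3}$$
Indeed, the right side of (2) is $\sum_{\mathcal E}\min(P_j,Q_j)$. Inequality (3) follows from the triangle inequality $\sqrt{Q_j(\mathcal E)}\le\sqrt{P_j(\mathcal E)}+\sqrt{\iota_j}$.

**Step 2: upper confidence bounds.** Let $\bar D_j(y,a)$ and $\bar V_j(y,a)$ be the averages of $D$ and $|D|$ over the first $n_j$ observations. Define
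$$U_j(y)=\min_a\Bigl[\bar D_j(y,a)+2\sqrt{B_j\bar V_j(y,a)}\Bigr]+3B_j.$$

Let $\hat p$ be the average of $n_j$ i.i.d. variables in $[0,1]$ with mean $p$. By the Chernoff and Bernstein inequalities, each of
$$p-\hat p\le\sqrt{2pB_j},\qquad\hat p-p\le\sqrt{2pB_j}+B_j$$
fails with probability at most $\exp(-\Lambda)$. The first implies $p-\hat p\le\sqrt{2\hat pB_j}+2B_j$. The second implies $\hat p-p\le\sqrt{2\hat pB_j}+B_j$.

Condition on $(\mathbf Z,Y)$. Apply the first bound to the positive part of $D$ and the second to its negative part. A union bound over $a$ and $j$ gives
$$\Pr\bigl(\psi(Y)>U_j(Y)\text{ for some }j\bigr)\le2q(J+1)\exp(-\Lambda)\le C2^{-J/2}.\tag{4}$$

At the sampled node, choosing $a=A$ gives $U_j(X)\le u+e_j+3B_j$, where
$$e_j=|\bar D_j(X,A)-u|+2\sqrt{B_j\bar V_j(X,A)}.$$
Since $D^2\le|D|$, we have
$$\|e_j\|_2\le\sqrt{\alpha/n_j}+2\sqrt{\alpha B_j}\le3\sqrt{\alpha B_j}.$$
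Also $\mathbb E|u|\le\alpha$. Thus the event $G_j=\{|u|+e_j>3B_j\}$ satisfies
$$\Pr(G_j)\le\Pr(|u|>B_j)+\Pr(e_j>2B_j)\le4\alpha/B_j.\tag{5}$$
Outside $G_j$ we have $u\ge-3B_j$ and $U_j(X)\le6B_j$.

Let $\lambda_j$ be the Lebesgue measure of $\{\theta:|\theta|\ge6B_j,\ u\le\theta<U_j(X)\}$. Then $\lambda_j\le(e_j+3B_j)\mathbf 1_{G_j}$, so
$$\|\lambda_j\|_2\le9\sqrt{\alpha B_j}.\tag{6}$$

**Step 3: one threshold.** Fix $\theta$ with $6B_i\le|\theta|<12B_i$, where $0\le i\le J$. Let $T(y)$ be the first $j\in\{i,\dots,J\}$ with $U_j(y)\le\theta$, or $\infty$ if there is none. The event $\{T(y)=j\}$ is determined by $y$ and the first $n_j$ observations. Put
$$\Delta_j=\Pr(u\le\theta,\ T(X)=j)-\Pr(T(Y)=j).$$
By (2), $\Delta_j\le\mathbb E[w_j\mathbf 1\{u\le\theta,\ T(X)=j\}]$. We bound $\Delta_j$ in three cases.

- If $j>i$, then $\Delta_j\le\mathbb E[w_j\mathbf 1\{u\le\theta<U_{j-1}(X)\}]$.
- If $j=i$ and $\theta<0$, then $\{u\le\theta\}\subseteq G_i$. Cauchy–Schwarz and (5) give $\Delta_i\le4\sqrt{\alpha\iota_i/B_i}$.
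- If $j=i$ and $\theta>0$, then $\Delta_i\le\Pr(U_i(Y)>\theta)-\Pr(U_i(X)>\theta)$ and $\{U_i(X)>\theta\}\subseteq G_i$. So (3) and (5) give $\Delta_i\le4\sqrt{\alpha\iota_i/B_i}+\iota_i$.

If $T(X)=\infty$, then $U_J(X)>\theta$. If $T(Y)<\infty$, then $\psi(Y)\le\theta$ outside the event in (4). Summing over $j$ therefore gives
$$\begin{aligned}\Pr(u\le\theta)-\Pr(\psi(Y)\le\theta)\le{}&C2^{-J/2}+\Pr(u\le\theta<U_J(X))+4\sqrt{\alpha\iota_i/B_i}+\iota_i\\&+\sum_{j>i}\mathbb E\bigl[w_j\mathbf 1\{u\le\theta<U_{j-1}(X)\}\bigr].\end{aligned}$$

**Step 4: integration.** The integral of the left side over $\theta\in[-1,1]$ is $\mathbb E\psi(Y)-\mathbb Eu$. Thresholds with $|\theta|<6B_J$ contribute at most $12B_J$. Thresholds with index $i$ have measure at most $12B_i$, and $j>i$ implies $|\theta|\ge6B_{j-1}$. Hence
$$\mathbb E\psi(Y)-\mathbb Eu\le C2^{-J/2}+\mathbb E\lambda_J+C\sum_{i=0}^J\bigl(\sqrt{\alpha B_i\iota_i}+B_i\iota_i\bigr)+\sum_{j=1}^J\mathbb E[w_j\lambda_{j-1}].$$
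By (6), $\mathbb E\lambda_J\le9\cdot2^{-J/2}$ and $\mathbb E[w_j\lambda_{j-1}]\le C\sqrt{\alpha B_j\iota_j}$. Finally, $\sum_j\sqrt{B_j\iota_j}\le\sqrt{(J+1)K}$. ∎

## 4. Proof of Theorem 4

A *point* is a pair (variable, label). For $R$ points with distinct variables, let $W$ be the cost of the corresponding constraint. If a variable is repeated, put $W=0$. Define $W^-$ on $R-1$ points in the same way from $c^-$. Both functions are symmetric.

Put $\ell=\ln(R/\varepsilon)\ge1$. The constants $C$ below do not depend on $C_*$. Taking $C_*$ large, we may assume $R^2/n\le R^2/k\le\gamma\varepsilon/4$.

### 4.1 Replacing the nodes one at a time

Draw $X_1,\dots,X_k$ independently and uniformly from $[n]$. Let $S$ be a uniform $k$-set containing all of them. By symmetry under permutations of $[n]$, the set $S$ is uniform and independent of the pattern of equalities among the $X_i$. Moreover, given $S$ and that $R$ specified $X_i$ are distinct, these form a uniform $R$-subset of $S$.

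Fix an optimal assignment $f_S$ for each $S$, and put $A_i=f_S(X_i)$. The state $\mathbf Z=((X_i,A_i))_{i\le k}$ is exchangeable.

We define functions $F_k,F_{k-1},\dots,F_1:[n]\to[q]$, in this order, each depending on $\mathbf Z$. Let $Y,Y_1,\dots,Y_k$ be fresh independent uniform elements of $[n]$. For $0\le t\le k$ set
$$Z_i^t=\begin{cases}(X_i,A_i),&i\le t,\\(Y_i,F_i(Y_i)),&i>t.\end{cases}$$
Given $F_{t+1},\dots,F_k$, let
$$h_t(y,a)=\mathbb E\bigl[W((y,a),Z^t_{I'})\mid\mathbf Z\bigr],$$
where $I'$ is a uniform $(R-1)$-subset of $[k]\setminus\{t\}$. Let $F_t(y)$ be the least label minimizing $h_t(y,\cdot)$.

Let $I$ be a uniform $R$-subset of $[k]$, and put $m_t=\mathbb EW(Z^t_I)$ and $M=\max_tm_t$. The configurations $Z^t$ and $Z^{t-1}$ differ only in position $t$. Therefore
$$m_{t-1}-m_t=\frac Rk\Bigl(\mathbb E\min_ah_t(Y,a)-\mathbb Eh_t(X_t,A_t)\Bigr).\tag{7}$$

The endpoints satisfy
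$$m_k\le\mathbb E\operatorname{opt}(S),\qquad m_0\ge\operatorname{opt}-R^2/k.\tag{8}$$
The first inequality follows from the coupling above, since $W$ vanishes on repeated variables.

For the second, fix $\mathbf Z$, choose a uniformly random map $\pi:[n]\to[k]$, and assign $v\mapsto F_{\pi(v)}(v)$. The expected cost of this assignment is at least $\operatorname{opt}$. On any given constraint, $\pi$ is injective except with probability at most $R^2/(2k)$. Hence
$$\operatorname{opt}\le\mathbb E[W(Z_I^0)\mid\mathbf Z,\ Y_I\text{ distinct}]+\frac{R^2}{2k}\le\mathbb E[W(Z^0_I)\mid\mathbf Z]+\frac{R^2}{2n}+\frac{R^2}{2k}.$$

### 4.2 The total information is small

A *probe* consists of a uniform sequence $(i_1,\dots,i_R)$ of distinct indices in $[k]$, together with independent uniform $y_1,\dots,y_R\in[n]$. At time $t$, position $s$ of the probe reads the point $(X_{i_s},A_{i_s})$ if $i_s\le t$, and the point $(y_s,F_{i_s}(y_s))$ otherwise.

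For $t\ge1$, delete the position whose index is $t$ if there is one, and otherwise delete the last position. Call the remaining $R-1$ points $\omega^t$. Their indices form a uniform $(R-1)$-subset of $[k]\setminus\{t\}$. Independent probes give observations $\omega^t_1,\omega^t_2,\dots$ that are i.i.d. given $\mathbf Z$.

**Lemma 7.** *For every $N$, $\ \sum_{t=1}^k\mathrm I(X_t;\omega_1^t,\dots,\omega_N^t)\le2NRL$.*

*Proof.* Use the same list $\Gamma$ of $N$ probes at all times. Let $b^t\in[q]^{NR}$ be the labels read at time $t$, before any deletion. Put
$$H_t=\mathrm H(b^t\mid\Gamma,X_1,\dots,X_t).$$
Let $\tilde b^t$ be $b^t$ with the positions of index $t$ removed.

The observations are a function of $(\Gamma,X_{<t},\tilde b^t)$, and $X_t$ is independent of $(\Gamma,X_{<t})$. Hence
$$\mathrm I(X_t;\omega^t_1,\dots,\omega^t_N)\le\mathrm H(\tilde b^t\mid\Gamma,X_{<t})-\mathrm H(\tilde b^t\mid\Gamma,X_{\le t}).$$
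The first entropy is at most $H_{t-1}$, because $\tilde b^t$ is also a subvector of $b^{t-1}$. The second is at least $H_t-NRL/k$, because the expected number of removed labels is $NR/k$. The sum over $t$ telescopes to at most $H_0+NRL\le2NRL$. ∎

Apply Lemma 6 at time $t$, with $(X,A)=(X_t,A_t)$ and the leave-one-node-out difference
$$D(y,a,\omega)=W((y,a),\omega)-W^-(\omega).$$
Here $d(y,a)$ differs from $h_t(y,a)$ by a function of $\mathbf Z$ alone, which cancels in (7). Write $\alpha_t$ and $K_t$ for the parameters of Lemma 6. We obtain
$$m_{t-1}-m_t\le\frac{CR}k\bigl(\sqrt{\alpha_tJK_t}+K_t+2^{-J/2}\bigr).\tag{9}$$
Lemma 7 gives
$$\bar K:=\frac1k\sum_tK_t\le\frac{2(J+1)\Lambda RL}k.\tag{10}$$

### 4.3 Exchangeability and the jackknife sum

By downward induction on $s$, the function $F_s$ is unchanged when the first $s-1$ entries of $\mathbf Z$ are permuted. So the law of $Z^t$ is invariant under permutations of its first $t$ entries. Thus, for every $i\le t$,
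$$\mathbb E\bigl[\,|W(Z^t_I)-W^-(Z^t_{I\setminus i})|\ \big|\ i\in I\bigr]=\alpha_t.$$
Summing over $i\le t$ and using (1),
$$\frac{tR}k\alpha_t\le\mathbb E\sum_{i\in I}|W(Z^t_I)-W^-(Z^t_{I\setminus i})|\le\kappa(m_t+\varepsilon)+\frac{R^2}n\le\kappa(M+2\varepsilon).$$
The term $R^2/n$ covers tuples with a repeated variable. These have probability at most $R^2/(2n)$, and for them at most two summands are nonzero.

Use $\alpha_t\le1$ for $t\le\varepsilon k/R$, and the displayed bound for larger $t$. This gives
$$\bar\alpha:=\frac1k\sum_t\alpha_t\le\frac\varepsilon R+\frac{\kappa(M+2\varepsilon)(1+\ell)}R\le\frac{C\kappa\ell(M+\varepsilon)}R.\tag{11}$$

### 4.4 Conclusion

The right side of (9) is nonnegative. Summing it over all $t$ and applying Cauchy–Schwarz gives
$$M-m_k\le CR\bigl(\sqrt{\bar\alpha J\bar K}+\bar K+2^{-J/2}\bigr).$$
Choose $J=O(\ell)$ so that the last term contributes at most $\varepsilon/100$. Then $\Lambda\le CL\ell$. Put $\Delta=\kappa R^2L^2\ell^4/k$, so that $\Delta\le\gamma\varepsilon/C_*$. By (10) and (11),
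$$M-m_k\le C\sqrt{\Delta(M+\varepsilon)}+C\Delta+\frac\varepsilon{100}\le\frac\gamma4(M+\varepsilon)+\frac{C\Delta}\gamma+\frac\varepsilon{100}.$$
For large $C_*$ this is at most $\gamma M/4+\varepsilon/4$. Since $M\ge m_0$, (8) yields
$$\mathbb E\operatorname{opt}(S)\ge(1-\gamma/4)\operatorname{opt}-\varepsilon/2.\tag{12}$$

It remains to bound the fluctuations. Let $f^*$ be optimal for the whole instance, and put $V=\operatorname{cost}_S(f^*)$. Then $V\ge\operatorname{opt}(S)$ and $\mathbb EV=\operatorname{opt}$.

Let $U$ be the average of $W$ over all $R$-subsets of the $k$ independent points $(X_i,f^*(X_i))$. Then $\mathbb E[U\mid S]=pV$, where $p\ge1/2$ is the probability that $R$ independent draws from $[n]$ are distinct. The variance of a U-statistic of order $R$ is at most $R/k$ times the variance of its kernel [Ho48]. So $\operatorname{Var}U\le(R/k)\,p\operatorname{opt}$, and hence $\operatorname{Var}V\le2R\operatorname{opt}/k$. By (12),
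$$\mathbb E|\operatorname{opt}(S)-\operatorname{opt}|\le\mathbb E[V-\operatorname{opt}(S)]+\sqrt{\frac{2R\operatorname{opt}}k}\le\frac\gamma4\operatorname{opt}+\frac\varepsilon2+\frac\gamma2\operatorname{opt}+\frac R{\gamma k}.$$
This is at most $\gamma\operatorname{opt}+\varepsilon$. ∎

## 5. Lower bounds

### 5.1 A common gadget

Let $b=\lfloor\log_2q\rfloor$. We use $2^b$ labels and treat any others as duplicates.

Each variable has one of finitely many *types*, and costs depend only on types and labels. We let $n\to\infty$ with the types in exact proportions and all other parameters fixed. Sampling $r$ or $k$ variables without replacement is then within $o(1)$ of independent sampling in total variation. We therefore compute with independent samples.

Fix an integer $N\ge r$. A *cell* is a triple $(g,i,p)\in[N]\times[b]\times[b]$, where $g$ is its *group*. There are $\nu=Nb^2$ cells. A *table* $z$ gives each cell a bit, so it has columns $z_{g,i}\in\mathbb F_2^b$. A *literal* $(g,i,p,v)$ is a cell together with a bit $v$.

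- Half of the variables are **checkers**. Their types are uniform over $(g,x)\in[N]\times\mathbb F_2^b$, and their labels are vectors $a\in\mathbb F_2^b$.
- The other half are **readers**. A labelled reader makes a *claim* $(g,i,u)$, meaning "$z_{g,i}=u$". In both constructions below, at most a $2/N$ fraction of the readers are able to make a claim in any given group.

A claim $(g,i,u)$ *conflicts* with a checker of type $(g,x)$ and label $a$ if $\langle u,x\rangle\ne a_i$. A labelling is *honest* for $z$ if all claims are true and every checker answers $a_i=\langle z_{g,i},x\rangle$ for all $i$. Honest labellings have no conflicts.

Fix any assignment. Let $\chi(g,i,u)$ be the fraction of checkers in group $g$ that conflict with the claim $(g,i,u)$. Let $\bar\chi$ be the mean of $\chi$ over the readers. Distinct linear forms over $\mathbb F_2$ disagree on half of their inputs, so
$$\chi(g,i,u)+\chi(g,i,u')\ge1/2\qquad\text{whenever }u\ne u'.\tag{13}$$

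We also have
$$\Pr(r\text{ independent variables contain a conflict})\ge\min\Bigl(\frac13,\frac{r^2\bar\chi}{108N}\Bigr).\tag{14}$$
To see this, put $h=\lfloor r/2\rfloor\ge r/3$. Let $Z$ count the conflicts between a reader among the first $h$ variables and a checker among the next $h$. Then $\mathbb EZ=h^2\bar\chi/(4N)$. A fixed variable conflicts with a random one with probability at most $1/N$, so
$$\mathbb EZ^2\le\mathbb EZ\,(1+2h/N+\mathbb EZ)\le\mathbb EZ\,(2+\mathbb EZ).$$
Therefore $\Pr(Z>0)\ge\mathbb EZ/(2+\mathbb EZ)\ge\min(1,\mathbb EZ)/3$, which gives (14).

### 5.2 Proof of Theorem 2(b)

Assume $\varepsilon\le1/2000$ and take $N=\lfloor r^2/(2000\varepsilon)\rfloor$. A reader's type is a pair of independent uniform literals. Its label selects one of them, say $(g,i,p,v)$, together with a claim $(g,i,u)$ satisfying $u_p=v$. There are exactly $2\cdot2^{b-1}=2^b$ such labels. An $r$-set costs $1$ if it contains a conflict and $0$ otherwise.

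**The instance is far.** Fix an assignment. Call a literal *expensive* if every claim consistent with it has $\chi\ge1/4$. By (13), at least one of the two literals of each cell is expensive. So at least a quarter of the readers have two expensive literals, and $\bar\chi\ge1/16$. By (14),
$$\operatorname{opt}\ge\min\Bigl(\frac13,\frac{r^2}{1728N}\Bigr)-o(1)>\varepsilon.$$

**A small sample is satisfiable.** Let $k\le\nu/10$. Form a multigraph on the cells with one edge for each sampled reader, joining its two cells. The expected number of cycles, including loops and double edges, is at most $\sum_{j\ge1}(2k/\nu)^j\le1/4$.

If the multigraph is a forest, root each tree and give each edge its endpoint farther from the root. Each reader now has a private cell. Choose a table that satisfies each reader's literal at that cell, and label the sample honestly. Thus the sample is satisfiable with probability at least $3/4-o(1)$.

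Now run any tester that examines $k$ variables on a randomly relabelled copy of the instance. Even if it chooses them adaptively, they form a uniform sample. A satisfiable subinstance extends to a satisfiable instance by setting all other costs to zero, so a one-sided tester must accept it. The tester therefore rejects with probability at most $1/4+o(1)$. Since $\nu=\Omega(r^2L^2/\varepsilon)$, the theorem follows. ∎

### 5.3 Proof of Theorem 1(b)

Put $\tau=\varepsilon/(36\gamma)\le1/36$ and $N=\lfloor r^{3/2}/(36\tau)\rfloor\ge r$. A reader's type is now one uniform literal $(g,i,p,v)$, and its label is an arbitrary claim $(g,i,u)$. Its *sign* is $+1$ if $u_p=v$ and $-1$ otherwise. Checkers have sign $0$.

Let $\phi(x)$ be $x/(3\sqrt r)$ truncated to $[-1,1]$. An $r$-set with signs $s_1,\dots,s_r$ costs
$$\tfrac12\,\mathbf 1\{\text{it contains a conflict}\}+\tfrac\tau4\bigl(1-\phi(s_1+\dots+s_r)\bigr).$$

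**The optimum is $\tau/4+o(1)$.** An honest labelling has no conflicts and symmetrically distributed signs, so it achieves this value.

Conversely, fix an assignment and let $\beta$ be the mean sign over all variables. For a given cell, let $u^0,u^1$ be the claimed columns of independent random readers of that cell with $v=0$ and $v=1$. The mean sign of the cell's readers is
$$\Pr(u^0_p=0)+\Pr(u^1_p=1)-1\le\Pr(u^0\ne u^1).$$
By (13), their mean value of $\chi$ is at least $\Pr(u^0\ne u^1)/4$. The mean sign over all readers is $2\beta$, so averaging over cells gives $\bar\chi\ge\beta_+/2$.

By (14) and the choice of $N$, the conflict term has mean at least
$$\min\Bigl(\frac16,\frac{r^2\beta_+}{432N}\Bigr)\ge\frac\tau4\min\Bigl(1,\frac{\sqrt r\,\beta_+}3\Bigr).$$
The signs equal $\pm1$ with probabilities $1/4\pm\beta/2$. The function $\phi$ is odd, nondecreasing and $1/(3\sqrt r)$-Lipschitz. A monotone coupling with the case $\beta=0$ therefore gives
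$$\mathbb E\phi(s_1+\dots+s_r)\le\min(1,\sqrt r\,\beta_+/3).$$
Hence every assignment costs at least $\tau/4-o(1)$.

**The sample does better.** For each cell $\zeta$, let $D_\zeta$ be the number of its sampled readers with $v=1$ minus the number with $v=0$. Choose the table by majority vote in each cell, and label the sample honestly. There are no conflicts, and the $k$ signs sum to $G=\sum_\zeta|D_\zeta|$.

We claim that the average of $\phi$ over the $r$-subsets of the sample is at least
$$\tfrac16\min(1,\sqrt r\,G/k).\tag{15}$$
Replace $G$ of the signs $+1$ by $0$. The average is then zero by symmetry. Restore these signs one at a time. No step decreases the average.

Consider a step at which the current total is $j<k/\sqrt r$. Let $\xi$ be the sum of $r-1$ signs drawn without replacement from the other $k-1$. These draws have nonpositive covariances, so
$$\mathbb E\xi^2\le r+(rj/k)^2\le2r.$$
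Thus $|\xi|\le2\sqrt r$ with probability at least $1/2$, and in that case $\phi(\xi+1)-\phi(\xi)=1/(3\sqrt r)$. A random $r$-subset contains the restored sign with probability $r/k$. The step therefore gains at least $\sqrt r/(6k)$. There are at least $\min(G,k/\sqrt r)$ such steps, which proves (15).

Next we bound $G$ from below. With $\lambda=k/(2\nu)$ we have $\mathbb ED_\zeta^2=\lambda$ and $\mathbb ED_\zeta^4\le\lambda+3\lambda^2$. Hölder's inequality gives
$$\mathbb E|D_\zeta|\ge\frac{\lambda}{\sqrt{1+3\lambda}}\ge\tfrac12\min(\lambda,\sqrt\lambda).$$
Put $H=\min(k,\sqrt{k\nu})$. Then $\mathbb EG\ge H/4$. Also $\mathbb EG^2\le H^2$, because $G\le k$ and $G^2\le\nu\sum_\zeta D_\zeta^2$. The Paley–Zygmund inequality gives $\Pr(G\ge H/8)\ge1/64$.

Combining this with (15), for absolute constants $c_1,c_2>0$,
$$\operatorname{opt}-\mathbb E\operatorname{opt}(S)\ge c_1\tau\min\Bigl(1,\sqrt{\frac{r\nu}k}\Bigr)-o(1)\ge c_2\,\varepsilon\min\Bigl(\frac1\gamma,\sqrt{\frac{r^{5/2}L^2}{\gamma\varepsilon k}}\Bigr)-o(1).$$
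For small enough $c_0$ this is at least $3\varepsilon-o(1)$. On the other hand, $\gamma\operatorname{opt}+\varepsilon<2\varepsilon$ for large $n$.

**Making the costs $0/1$.** Replace each $c_e$ by $\mathbf 1\{c_e>\eta_e\}$, where the $\eta_e$ are independent and uniform in $[0,1]$. Since $\binom nr/n\to\infty$, Hoeffding's inequality and a union bound over the $q^n$ assignments show that $\operatorname{opt}$ changes by $o(1)$ with probability $1-o(1)$. The expected cost of the majority labelling of $S$ is unchanged. Some choice of the $\eta_e$ therefore preserves the gap up to $o(1)$. ∎
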